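\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bD}{\mathbb{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\re}{\mathrm{Re}\,}

\begin{document}

\title{A reverse canonical class inequality\\ and the signatures of Kodaira fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a semistable fibration of genus $g$ with $s$ singular fibers over a curve of genus $b$, the canonical class inequality bounds $K_f^2$ from above by $(2g-2)(2b-2+s)$. We prove a bound in the opposite direction, in which this quantity is multiplied by a spectral gap of the monodromy and divided by $\log g+8$. It follows that the Kodaira fibred surfaces with a given signature and with atoroidal (for instance, word hyperbolic) fundamental group form finitely many deformation families. For Kodaira fibrations with injective monodromy, we show that the signature bounds the base genus linearly, with a constant independent of $g$.
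\end{abstract}

\section{Introduction}

All varieties are defined over $\mathbb C$. A \emph{Kodaira fibration} is a smooth, non-isotrivial fibration $f\colon X\to C$ of a projective surface over a curve. Let $g$ be the genus of its fibers and $b$ the genus of $C$. Then $g\geq3$ and $b\geq2$. The Chern numbers and the signature of $X$ satisfy
\begin{equation}\label{eq-chern}
c_2(X)=4(g-1)(b-1),\qquad c_1^2(X)-2c_2(X)=3\sigma(X)=K_f^2=12\chi_f,
\end{equation}
where $K_f$ is the relative canonical divisor and $\chi_f=\deg f_*\mathcal O_X(K_f)$.

The geography problem for these surfaces asks which triples $(g,b,\sigma)$ occur. It goes back to the examples of Kodaira \cite{Ko67} and Atiyah \cite{At69}, and \cite{Ca17} is a survey. Most of the work concerns large signatures. Liu \cite{Li96} proved that the slope $c_1^2/c_2$ is less than $3$. Catanese--Rollenske \cite{CR09} reached the value $8/3$, and very recently Lin \cite{Lin26} bounded the slope away from $3$.

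Small signatures were studied in \cite{BD02,LLR20}. Here the only general restriction we know of is that $\sigma(X)$ is a positive multiple of $4$. Topology gives no lower bound in terms of $g$: by Meyer \cite{Me73}, there are differentiable surface bundles of signature $4$ with any fiber genus $g\geq3$.

We study the following question: \emph{when does the signature of a Kodaira fibration bound its topology?} Some hypothesis is needed. A double cover of $C$ with many branch points only doubles the signature, while it makes the base genus as large as we like. The pullback fibration has non-injective monodromy, and its fundamental group contains a product of free groups. We show that, once such features are excluded, the signature does control the topology.

The main inequality allows singular fibers. Let $f\colon X\to C$ be a relatively minimal, non-isotrivial fibration of genus $g\geq2$ with $s$ singular fibers. Let $\kappa(f)$ be its modular invariant, which equals $K_f^2$ if $f$ is semistable. In the semistable case, Vojta's canonical class inequality \cite{Vo88} reads
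\begin{equation}\label{eq-vojta}
\kappa(f)\leq(2g-2)(2b-2+s).
\end{equation}
Let $C^\circ\subseteq C$ be the set of regular values, with its hyperbolic metric. Each essential closed curve on a smooth fiber determines a covering of $C^\circ$, namely the one associated with its stabilizer under the monodromy. Let $\beta(f)$ be the infimum of the bottoms of the spectra of these coverings; see Section \ref{sec-mon}.

\begin{theorem}\label{thm1}
Every relatively minimal, non-isotrivial fibration $f$ of genus $g\geq2$ satisfies
$$\kappa(f)\;\geq\;\frac{\beta(f)}{\log g+8}\,(2g-2)(2b-2+s).$$
If $\pi_1\big(f^{-1}(C^\circ)\big)$ has no subgroup isomorphic to $\bZ\times F_2$, where $F_2$ is the free group of rank two, then $\beta(f)\geq\frac14$.
\end{theorem}

The last hypothesis holds if the group is atoroidal, that is, if it contains no $\bZ^2$. In particular it holds for word hyperbolic groups.

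\begin{corollary}\label{cor1}
Let $f\colon X\to C$ be a Kodaira fibration such that $\pi_1(X)$ does not contain $\bZ\times F_2$. Then
$$\sigma(X)\geq\frac{(g-1)(b-1)}{3(\log g+8)},\qquad\quad \frac{c_1^2(X)}{c_2(X)}\geq2+\frac1{4(\log g+8)}.$$
For each value of the signature, these surfaces form finitely many deformation families.
\end{corollary}

To bound the base genus alone, it is enough that the monodromy be injective.

\begin{theorem}\label{thm2}
Let $f\colon X\to C$ be a Kodaira fibration. Let $\lambda_0$ be the bottom of the spectrum of the covering of $C$ defined by the kernel of the monodromy $\pi_1(C)\to\Mod_g$. Then
$$\sigma(X)\geq\frac{16}{13}\,\lambda_0\,(b-1).$$
In particular, if the monodromy is injective, then $b\leq1+\frac{13}4\sigma(X)$.
\end{theorem}

Theorem \ref{thm1} is proved by attaching to each hyperbolic surface a random closed curve. This curve is essential with probability at least $1/e$, and its law varies slowly with respect to the Weil--Petersson metric. The same construction gives a Margulis-type statement in Teichm\"uller space $\CT_g$, with a constant that grows with the genus.

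\begin{theorem}\label{thm3}
Suppose that $\gamma_1,\gamma_2\in\Mod_g$ freely generate a group whose non-trivial elements are all pseudo-Anosov. Then for every $S\in\CT_g$,
$$\max_{i=1,2}d_{WP}(S,\gamma_iS)\geq\sqrt{\frac{g-1}{\log g+8}}.$$
\end{theorem}

\begin{remark}
(1). Kodaira fibrations with injective monodromy exist. Moreover, the monodromy of a Kodaira fibration is injective whenever $\pi_1(X)$ is a CAT(0) group. For both facts see Llosa Isenrich--Py \cite{LP21}. \'Etale base changes multiply $\sigma(X)$ and $b-1$ by the same factor, so the linear growth in Theorem \ref{thm2} is optimal. By \eqref{eq-vojta} and Example \ref{exa}, the dependence on $g$ in Theorem \ref{thm1} is optimal up to the logarithm.

(2). Atoroidal surface bundles over surfaces were first constructed by Kent--Leininger \cite{KL24}. Lafont--Miller--Ruffoni \cite{LMR24} showed that infinitely many of them have signature zero, and these carry no complex structure. By \cite{Kot99}, a complex surface which is a differentiable surface bundle, with base and fiber of genus at least two, is a holomorphic one. So Corollary \ref{cor1} gives a non-existence statement for every signature: among the total spaces of atoroidal bundles of given signature, only finitely many diffeomorphism types are complex. We do not address the existence of complex examples.

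(3). The idea of testing a spectral gap on the square root of an equivariant family of probability measures is classical; compare Besson--Courtois--Gallot \cite{BCG91}. Lemma \ref{lem-var} is a finite-time form of the variance computation in McMullen \cite{Mc08}.
\end{remark}

\section{Preliminaries}

\subsection{Teichm\"uller space}

Fix a closed oriented surface $F$ of genus $g\geq2$. Hyperbolic metrics have curvature $-1$, so the area of such a metric on $F$ is
$$A=4\pi(g-1).$$
We refer to \cite{IT92,Tr92} for the following facts. A tangent vector to $\CT_g$ at $S$ is represented by a unique harmonic Beltrami differential $\mu$. Its Weil--Petersson norm is given by
$$\|\mu\|^2=\int_S|\mu|^2\,dA.$$
If the metric of $S$ is $m_0=\varrho\,|dz|^2$, then $q=\varrho\,\bar\mu\,dz^2$ is a holomorphic quadratic differential, and $|q(w,w)|=|\mu|$ for each unit vector $w$. By Ahlfors' lemma, $\mu$ is tangent to a smooth path $m_t$ of hyperbolic metrics on $F$ with
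\begin{equation}\label{eq-path}
\dot m_0=2\,\re q.
\end{equation}
This tensor is trace-free, so the derivative of the area form vanishes at $t=0$. The first variation formula gives, for the length $\ell$ of a unit speed geodesic segment $\alpha$ with fixed end points,
\begin{equation}\label{eq-first}
\dot\ell=\int_0^\ell\re q\big(\alpha'(u),\alpha'(u)\big)\,du.
\end{equation}

The trivial bound for $\dot\ell^{\,2}$ is quadratic in $\ell$. On average, however, it grows only linearly. Let $\varphi_u$ be the geodesic flow on the unit tangent bundle $T^1S$, and let $dw$ be the Liouville measure of total mass one.

\begin{lemma}\label{lem-var}
Put $h(w)=\re q(w,w)$. Then for every $r\geq0$,
$$V(r):=\int_{T^1S}\Big(\int_0^rh(\varphi_uw)\,du\Big)^2dw\;\leq\;\frac43\cdot\frac{\|\mu\|^2}A\cdot r.$$
\end{lemma}

\begin{proof}
Fix $x\in S$. Identify the universal cover with the unit disc so that $0$ lies over $x$, and write $q=Q(z)\,dz^2$. Let $w_\theta$ be the unit vector at $0$ with argument $\theta$, and put $\tau=\tanh(u/2)$. Then
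$$h(\varphi_uw_\theta)=\frac{(1-\tau^2)^2}4\,\re\big(Q(\tau e^{i\theta})e^{2i\theta}\big).$$
Expand $Q$ in a power series. Only its constant term contributes to the next integral, so
$$\frac1{2\pi}\int_0^{2\pi}h(w_\theta)\,h(\varphi_uw_\theta)\,d\theta
=\frac{(1-\tau^2)^2}2\cdot\frac{|Q(0)|^2}{16}=\frac{|\mu(x)|^2}{2\cosh^4(u/2)}.$$
We average over $x$ and use the invariance of $dw$ under the flow. This gives
$$V(r)=\frac{\|\mu\|^2}{2A}\int_0^r\!\!\int_0^r\frac{du\,du'}{\cosh^4\big((u-u')/2\big)}.$$
The lemma follows, since $\int_{\mathbb R}\cosh^{-4}(u/2)\,du=\frac83$.
\end{proof}

\subsection{The modular invariant}

Let $f\colon X\to C$ be as in Theorem \ref{thm1}. The modular invariant $\kappa(f)$ is the degree of the pullback of the class $\kappa_1$ under the moduli map $C\to\overline{\mathcal M}_g$. Equivalently, $\kappa(f)=K_{\tilde f}^2/d$ for any semistable reduction $\tilde f$ of degree $d$.

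Since $f$ is not isotrivial, $C^\circ$ is hyperbolic. We write $C^\circ=\bD/G$, where $G=\pi_1(C^\circ)$. Its area is $2\pi(2b-2+s)$. The moduli map lifts to a holomorphic map
$$\Phi\colon\bD\longrightarrow\CT_g,$$
which is equivariant under the monodromy $\rho\colon G\to\Mod_g$. Let $\|\Phi'\|$ denote the Weil--Petersson norm of $d\Phi(v)$ for a unit vector $v$. It does not depend on the direction of $v$, and it descends to a function on $C^\circ$.

Wolpert \cite{Wo86,Wo90} proved that the Weil--Petersson form, divided by $\pi^2$, extends to a closed current on $\overline{\mathcal M}_g$ which represents $\kappa_1$, and that degrees on curves are computed by integrating it over the smooth locus. Thus
\begin{equation}\label{eq-wolpert}
\kappa(f)=\frac1{\pi^2}\int_{C^\circ}\|\Phi'\|^2\,dA.
\end{equation}
Both sides are multiplied by the degree under a base change, so \eqref{eq-wolpert} does not require $f$ to be semistable.

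\subsection{The monodromy and the spectrum}\label{sec-mon}

For a subgroup $H\subseteq G$, let $\lambda_0(H)$ be the bottom of the spectrum of $\bD/H$. This is the largest constant such that
\begin{equation}\label{eq-ray}
\int_{\bD/H}|\nabla\psi|^2\,dA\;\geq\;\lambda_0(H)\int_{\bD/H}\psi^2\,dA
\end{equation}
for all compactly supported smooth functions $\psi$. Since $\bD/H$ is complete, \eqref{eq-ray} holds for every $C^1$ function such that $\psi$ and $\nabla\psi$ are square integrable.

\begin{lemma}\label{lem-cyc}
If $H$ is trivial or cyclic, then $\lambda_0(H)\geq\frac14$.
\end{lemma}

\begin{proof}
Write $\Delta=\mathrm{div}\,\nabla$. Suppose that $u$ is a positive $H$-invariant function with $\Delta u\leq-\frac14u$. Then for compactly supported $\psi$,
$$\int|\nabla\psi|^2=\int u^2\,|\nabla(\psi/u)|^2-\int\frac{\Delta u}u\,\psi^2\geq\frac14\int\psi^2.$$
So it suffices to find such a $u$. We use the upper half-plane. If $H$ is trivial or generated by $z\mapsto z+1$, take $u=(\mathrm{Im}\,z)^{1/2}$. If $H$ is generated by $z\mapsto az$, take $u=(\sin\theta)^{1/2}$ with $\theta=\arg z$. In this case $\Delta u=-\frac14(1+\sin^2\theta)\,u$.
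\end{proof}

Let $\CC$ be the set of conjugacy classes of $\pi_1(F)$, and put $\CC^*=\CC\setminus\{1\}$. The group $G$ acts on $\CC$ through $\rho$. We denote the stabilizer of $c$ by $G_c$, and define
$$\beta(f)=\inf_{c\in\CC^*}\lambda_0(G_c).$$

\begin{lemma}\label{lem-ator}
If $\pi_1\big(f^{-1}(C^\circ)\big)$ does not contain $\bZ\times F_2$, then $\beta(f)\geq\frac14$.
\end{lemma}

\begin{proof}
The action of $G$ on $\CC$ is induced by conjugation in the extension
$$1\longrightarrow\pi_1(F)\longrightarrow\pi_1\big(f^{-1}(C^\circ)\big)\longrightarrow G\longrightarrow1.$$
So if $a\neq1$ represents $c$, the centralizer of $a$ in the middle group maps onto $G_c$.

A torsion-free Fuchsian group which is not cyclic contains $F_2$. If $G_c$ contained $F_2$, we could lift this free group to the centralizer of $a$. The lift meets $\pi_1(F)$ trivially, so together with $a$ it would generate $\bZ\times F_2$. Hence $G_c$ is trivial or cyclic, and Lemma \ref{lem-cyc} applies.
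\end{proof}

\begin{example}\label{exa}
Let $f$ be the family over a finite \'etale cover of a Teichm\"uller curve \cite{Ve89}, with the cover chosen so that $f$ is semistable. Such families exist in every genus. The hyperbolic elements of $G$ have pseudo-Anosov monodromy, so they fix no class in $\CC^*$. A torsion-free Fuchsian group without hyperbolic elements is trivial or cyclic. Therefore $\beta(f)\geq\frac14$.
\end{example}

\section{The construction}

The aim of this section is to construct the random closed curve and then to deduce the theorems.

\begin{proposition}\label{prop}
Let $g\geq2$. There are positive $C^1$ functions $p_c$ on $\CT_g$, indexed by $c\in\CC$, with the following properties.
\begin{enumerate}
\item[(i)] $\sum_{c\in\CC}p_c=1$, and $p_{\gamma c}(\gamma S)=p_c(S)$ for all $\gamma\in\Mod_g$.
\item[(ii)] $\sum_{c\in\CC^*}p_c\geq1/e$.
\item[(iii)] For every tangent vector $\mu$ of $\CT_g$,
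$$\sum_{c\in\CC}\big(d\sqrt{p_c}\,(\mu)\big)^2\leq\frac{\log g+8}{6\pi(g-1)}\,\|\mu\|^2.$$
\end{enumerate}
\end{proposition}

\begin{proof}
We choose a random geodesic segment of length about $\log g$. We then close it up by a second segment with the same end points, chosen independently according to the same conditional law.

\medskip\noindent\emph{Step 1. The definition.}
Put
$$L=\log g+1,\qquad\varepsilon=\frac1L,\qquad k(r)=\frac{\varepsilon}{4\pi}\,\big(\cosh(r/2)\big)^{-2-2\varepsilon}.$$
In terms of $y=\cosh^2(r/2)$, the hyperbolic disc of radius $r$ has area $4\pi(y-1)$, and
\begin{equation}\label{eq-k}
k(r)\cdot2\pi\sinh r\,dr=\varepsilon\,y^{-1-\varepsilon}\,dy.
\end{equation}
So $k$ is a decreasing radial probability density on the hyperbolic plane. We also have
\begin{equation}\label{eq-k2}
\Big|\frac{k'(r)}{k(r)}\Big|\leq1+\varepsilon,\qquad\quad
\int_0^\infty r\,k(r)\cdot2\pi\sinh r\,dr\leq L+\log4.
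\end{equation}
The second inequality follows from \eqref{eq-k} and $r\leq\log(4y)$.

For $x,x'\in F$, let $P(x,x')$ be the set of homotopy classes of paths from $x$ to $x'$. Fix a hyperbolic metric on $F$. For $\alpha\in P(x,x')$, let $\ell_\alpha$ be the length of the geodesic in the class $\alpha$. Put
$$k_\alpha=k(\ell_\alpha),\qquad K(x,x')=\sum_{\alpha\in P(x,x')}k_\alpha.$$
Unfolding to the universal cover gives $\int_FK(x,x')\,dA(x')=1$. We define
\begin{equation}\label{eq-p}
p_c=\frac1A\iint_{F\times F}\ \sum_{\substack{\alpha,\alpha'\in P(x,x')\\ [\alpha\cdot\alpha'^{-1}]=c}}\frac{k_\alpha\,k_{\alpha'}}{K(x,x')}\ dA(x)\,dA(x').
\end{equation}
These numbers are positive, and their sum is $\frac1A\iint K=1$. The definition is natural under diffeomorphisms of $F$. Hence the $p_c$ are functions on $\CT_g$, and they satisfy (i).

To check differentiability, consider a smooth family of hyperbolic metrics near a given one, whose lengths we denote by $\ell_\alpha^0$. The first derivatives of $\ell_\alpha$ in the parameters are $O(\ell_\alpha^0)$, uniformly in $x$, $x'$ and $\alpha$. So on a small parameter neighbourhood, $k_\alpha$ and its first derivatives are $O\big(e^{-(1+\varepsilon/2)\ell_\alpha^0}\big)$. The number of $\alpha\in P(x,x')$ with $\ell_\alpha^0\leq R$ is $O(e^R)$, and $K$ is bounded below by a positive constant. It follows that $p_c$ is $C^1$, and that \eqref{eq-p} can be differentiated term by term.

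\medskip\noindent\emph{Step 2. Proof of (ii).}
The loop $\alpha\cdot\alpha'^{-1}$ is trivial if and only if $\alpha=\alpha'$. Since $k$ is decreasing,
$$\frac1{K(x,x')}\sum_\alpha k_\alpha^2\leq\max_\alpha k_\alpha=k\big(\mathrm{dist}(x,x')\big).$$
For fixed $x$, the integral of the right-hand side over $x'$ equals the integral of $k$ over the Dirichlet domain centered at a lift of $x$. This domain has area $A$. As $k$ is decreasing, the integral is at most the one over the concentric disc of area $A$, which is $\{y\leq g\}$. By \eqref{eq-k},
$$p_1\leq\int_1^g\varepsilon\,y^{-1-\varepsilon}\,dy=1-g^{-\varepsilon}\leq1-\frac1e.$$

\medskip\noindent\emph{Step 3. Proof of (iii).}
We differentiate at $t=0$ along the path \eqref{eq-path}. The area form contributes nothing. Put
$$\xi_\alpha=\frac{\dot k_\alpha}{k_\alpha},\qquad\quad\bar\xi=\frac{\dot K}K=\sum_\alpha\frac{k_\alpha}K\,\xi_\alpha.$$
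The logarithmic derivative of the summand in \eqref{eq-p} is $\xi_\alpha+\xi_{\alpha'}-\bar\xi$. We apply the Cauchy--Schwarz inequality for each $c$ and then sum over $c$:
$$\sum_{c\in\CC}\frac{\dot p_c^{\,2}}{p_c}\leq\frac1A\iint\sum_{\alpha,\alpha'}\frac{k_\alpha k_{\alpha'}}K\,\big(\xi_\alpha+\xi_{\alpha'}-\bar\xi\,\big)^2\,dA\,dA.$$
Expanding the square shows that the inner sum equals $2\sum_\alpha k_\alpha\xi_\alpha^2-K\bar\xi^{\,2}$. By \eqref{eq-k2} we have $|\xi_\alpha|\leq(1+\varepsilon)|\dot\ell_\alpha|$. Hence
\begin{equation}\label{eq-fisher}
\sum_{c\in\CC}\frac{\dot p_c^{\,2}}{p_c}\leq\frac{2(1+\varepsilon)^2}A\iint\sum_\alpha k_\alpha\,\dot\ell_\alpha^{\,2}\,dA\,dA.
\end{equation}

Now parametrize the triples $(x,x',\alpha)$ by the initial unit vector and the length $r$ of the geodesic $\alpha$. Using \eqref{eq-first}, Lemma \ref{lem-var} and \eqref{eq-k2} in turn, we get
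\begin{equation}\label{eq-unfold}
\begin{aligned}
\frac1A\iint\sum_\alpha k_\alpha\,\dot\ell_\alpha^{\,2}\,dA\,dA
&=\int_0^\infty V(r)\,k(r)\cdot2\pi\sinh r\,dr\\
&\leq\frac43\cdot\frac{\|\mu\|^2}A\,(L+\log4).
\end{aligned}
\end{equation}
Since $L\geq1+\log2$,
$$\begin{aligned}
(1+\varepsilon)^2(L+\log4)&=L+2+\log4+\frac{1+2\log4}L+\frac{\log4}{L^2}\\
&\leq L+7=\log g+8.
\end{aligned}$$
Finally, $\big(d\sqrt{p_c}\,(\mu)\big)^2=\dot p_c^{\,2}/(4p_c)$. So \eqref{eq-fisher} and \eqref{eq-unfold} give
$$\sum_{c\in\CC}\big(d\sqrt{p_c}\,(\mu)\big)^2\leq\frac23\cdot\frac{\log g+8}A\,\|\mu\|^2,$$
which is (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $c\in\CC^*$, put $\psi_c=\sqrt{p_c\circ\Phi}$. By (i) we have $\psi_{hc}(ht)=\psi_c(t)$ for $h\in G$ and $t\in\bD$. Thus $\psi_c$ descends to $\bD/G_c$, and the sums $\sum_c\psi_c^2$ and $\sum_c|\nabla\psi_c|^2$ descend to $C^\circ$.

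Let $\mathcal R$ be a set of representatives of the $G$-orbits in $\CC^*$. Unfolding and (ii) give
$$\sum_{c\in\mathcal R}\int_{\bD/G_c}\psi_c^2\,dA=\int_{C^\circ}\sum_{c\in\CC^*}\psi_c^2\,dA\geq\frac{2\pi(2b-2+s)}e.$$
This quantity is finite by (i). Next we apply (iii) to the images of two orthonormal vectors and use \eqref{eq-wolpert}:
$$\begin{aligned}
\sum_{c\in\mathcal R}\int_{\bD/G_c}|\nabla\psi_c|^2\,dA
&\leq\frac{\log g+8}{3\pi(g-1)}\int_{C^\circ}\|\Phi'\|^2\,dA\\
&=\frac{\pi(\log g+8)}{3(g-1)}\,\kappa(f).
\end{aligned}$$
In particular, \eqref{eq-ray} applies to each $\psi_c$. Summing over $\mathcal R$, we obtain
$$\frac{\pi(\log g+8)}{3(g-1)}\,\kappa(f)\geq\beta(f)\cdot\frac{2\pi(2b-2+s)}e.$$
Equivalently,
$$\kappa(f)\geq\frac3e\cdot\frac{\beta(f)}{\log g+8}\,(2g-2)(2b-2+s).$$
As $e<3$, this proves the inequality. The last assertion is Lemma \ref{lem-ator}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
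Here $s=0$, $\kappa(f)=3\sigma(X)$ and $\beta(f)\geq\frac14$. Both inequalities follow from Theorem \ref{thm1} and \eqref{eq-chern}.

Now fix $\sigma(X)$. Since $b\geq2$, the first inequality bounds $g$, and then it bounds $b$. By \eqref{eq-chern}, only finitely many pairs of Chern numbers occur. The surfaces $X$ are minimal and of general type. For fixed Chern numbers, such surfaces have a quasi-projective moduli space \cite{Gi77}, so they form finitely many deformation families.
\end{proof}

For Theorem \ref{thm2} we use a different family of probability measures. They live on the monodromy group itself and come from a Poincar\'e series.

\begin{proof}[Proof of Theorem \ref{thm2}]
Realize $\CT_g$ as a bounded domain in $\mathbb C^{3g-3}$ by the Bers embedding \cite{IT92}. The group $\Gamma=\rho(G)$ acts on it properly discontinuously. Let $J_\gamma$ be the Jacobian determinant of $\gamma\in\Gamma$.

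For a small ball $U\subseteq\CT_g$, the translates $\gamma U$ overlap with bounded multiplicity. Therefore
$$\sum_{\gamma\in\Gamma}\int_U|J_\gamma|^2=\sum_{\gamma\in\Gamma}\mathrm{vol}(\gamma U)<\infty.$$
By the Cauchy estimates, the series $\sum_\gamma|J_\gamma|^2$ converges locally uniformly together with all its derivatives. On $\bD$ we put
$$a_\gamma=J_\gamma\circ\Phi,\qquad N=\sum_{\gamma\in\Gamma}|a_\gamma|^2,\qquad\psi_\gamma=\frac{|a_\gamma|}{\sqrt N}.$$
The $a_\gamma$ are holomorphic and have no zeros. For $h\in G$, the chain rule gives $a_\gamma(ht)=a_{\gamma\rho(h)}(t)/a_{\rho(h)}(t)$. Hence
\begin{equation}\label{eq-equiv}
N(ht)=\frac{N(t)}{|a_{\rho(h)}(t)|^2},\qquad\quad\psi_\gamma(ht)=\psi_{\gamma\rho(h)}(t).
\end{equation}

By the first identity, the formula $\|dz_1\wedge\cdots\wedge dz_{3g-3}\|^2=1/N$ defines a $G$-invariant metric on $\Phi^*K_{\CT_g}$. This bundle descends to the line bundle $M=\det f_*\mathcal O_X(2K_f)$ on $C$. By Riemann--Roch and \eqref{eq-chern},
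$$\frac1{4\pi}\int_C\Delta\log N\,dA=\deg M=K_f^2+\chi_f=\frac{13}4\,\sigma(X).$$

Since $\log|a_\gamma|$ is harmonic, $\Delta\log\psi_\gamma^2=-\Delta\log N$. We apply $\Delta$ to the identity $\sum_\gamma\psi_\gamma^2=1$ and find
$$0=\sum_\gamma\psi_\gamma^2\Big(\Delta\log\psi_\gamma^2+|\nabla\log\psi_\gamma^2|^2\Big)=-\Delta\log N+4\sum_\gamma|\nabla\psi_\gamma|^2.$$

By the second identity in \eqref{eq-equiv}, $\psi_1$ descends to $\widehat C=\bD/\ker\rho$, and the $\psi_\gamma$ are its translates. Unfolding gives
$$\int_{\widehat C}\psi_1^2\,dA=4\pi(b-1),\qquad
\int_{\widehat C}|\nabla\psi_1|^2\,dA=\frac14\int_C\Delta\log N\,dA=\frac{13\pi}4\,\sigma(X).$$
The inequality now follows from \eqref{eq-ray}. If $\rho$ is injective, then $\lambda_0\geq\frac14$ by Lemma \ref{lem-cyc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $\Psi(S)=\big(\sqrt{p_c(S)}\,\big)_{c\in\CC^*}\in\ell^2(\CC^*)$. By Proposition \ref{prop}, the map $\Psi$ is equivariant and $\|\Psi(S)\|^2\geq1/e$. Integrating (iii) along paths gives
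$$\|\Psi(S)-\Psi(S')\|^2\leq\frac{\log g+8}{6\pi(g-1)}\,d_{WP}(S,S')^2.$$

A pseudo-Anosov class fixes no element of $\CC^*$. So $\ell^2(\CC^*)$ is a multiple of the regular representation of $\langle\gamma_1,\gamma_2\rangle$. By Kesten's theorem \cite{Ke59}, the operator $\gamma_1+\gamma_1^{-1}+\gamma_2+\gamma_2^{-1}$ has norm $2\sqrt3$ on this space. Hence
$$\sum_{i=1,2}\|\Psi(\gamma_iS)-\Psi(S)\|^2\geq(4-2\sqrt3)\,\|\Psi(S)\|^2\geq\frac{2(2-\sqrt3)}e.$$
For at least one $i$ it follows that
$$d_{WP}(S,\gamma_iS)^2\geq\frac{6\pi(2-\sqrt3)}e\cdot\frac{g-1}{\log g+8}.$$
The first factor on the right is greater than $1$.
\end{proof}

\begin{remark}
Our results do not settle the question of the introduction for arbitrary monodromy. We expect that the \emph{fiber} genus of any Kodaira fibration is bounded in terms of its signature, but we have no proof. By Theorem \ref{thm1}, a sequence of Kodaira fibrations with bounded signature and $g\to\infty$ would have to satisfy $(b-1)\,\beta(f)=O(\log g/g)$. We also do not know whether the logarithm in Corollary \ref{cor1} can be removed.
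\end{remark}

\end{document}
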